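\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bdd}{\partial}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\rat}{\mathbb{Q}}

\begin{document}

\title{Connected sums of fibered knots and Property 2R}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knot has {\it Weak Property 2R} if every two-component link that contains it and surgers to $\#_2(S^1\times S^2)$ can be reduced to the unlink by handle-slides, once distant unknots and canceling Hopf pairs are allowed. Extending work of Gompf and Scharlemann on the square knot, Meier and Zupan proved this for $K\#-K$ when $K$ is a torus knot. We prove it for every fibered knot $K$.

If $K$ is also hyperbolic, no Hopf pairs are needed. If $K$ is the figure-eight knot, handle-slides alone suffice, so $K\#-K$ has Property 2R. Along the way we show that the Casson--Gordon homotopy $4$-sphere of a fibered knot is standard whenever the fibers of its prime summands are incompressible in the defining handlebody.
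\end{abstract}

\maketitle

\section{Introduction: Review of Property 2R and its weakenings}

A framed link $L\subset S^3$ of $n$ components is an {\em R-link} if surgery on it yields $\#_n(S^1\times S^2)$. Its framings and linking numbers are then zero. By Gabai's theorem \cite{Ga}, the only R-link with one component is the unknot. For larger $n$, new R-links can be made from the unlink by handle-slides, and the Generalized Property R Conjecture asserts that there are no others.

Call $L$ {\em slide-trivial} if handle-slides convert it to an unlink, and {\em stably trivial} if it becomes slide-trivial when a distant $0$-framed unlink is added. Call it {\em weakly trivial} if it can be reduced to an unlink when we are also allowed to add canceling Hopf pairs (that is, canceling $1$- and $2$-handles) and to remove them after the slides.

\begin{defin}
A knot has {\bf Property 2R} if every two-component R-link containing it is slide-trivial. It has {\bf Stable Property 2R}, respectively {\bf Weak Property 2R}, if every such link is stably, respectively weakly, trivial.
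\end{defin}

The last notion has a simple $4$-dimensional meaning. Attach $2$-handles to $D^4$ along an R-link $L$ and close up with $3$-handles and a $4$-handle. By \cite{LP} the result is a well-defined homotopy sphere $\Sigma_L$. Cerf theory shows that $L$ is weakly trivial if and only if $\Sigma_L$ is diffeomorphic to $S^4$; see the proof of \cite[Proposition 4.2]{GS}.

The unknot has Property 2R \cite{ST}. Gompf and Scharlemann \cite{GS} (see also \cite{GST}) described all two-component R-links containing the square knot. They exhibited a family of these links which are weakly trivial but which, because of their relation to the Andrews--Curtis Conjecture, are probably not slide-trivial. Certain other links in their description have since been shown to be stably trivial; see \cite{Di} and its references. The strongest general result is that of Meier and Zupan \cite[Theorem 1.2]{MZ}: if $K$ is a torus knot then $K\#-K$ has Weak Property 2R. Here $-K$ is the reversed mirror image of $K$. Their proof depends on the periodicity of the closed monodromy. We remove that restriction.

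\begin{thm}\label{thm:main}
For every fibered knot $K$, the knot $K\#-K$ has Weak Property 2R. More generally, so does $K_1\#K_2$ whenever $K_1$ and $K_2$ are fibered knots with isomorphic rational Alexander modules.
\end{thm}

Thus a homotopy $4$-sphere with no $1$-handles and two $2$-handles, one of them attached along such a knot, is standard. For hyperbolic knots more is true, in contrast to what is expected of the square knot.

\begin{thm}\label{thm:hyp}
If $K$ is a hyperbolic fibered knot then $K\#-K$ has Stable Property 2R. If $K$ is the figure-eight knot then $K\#-K$ has Property 2R.
\end{thm}

These statements are not vacuous. The knot $K\#-K$ lies in a two-component R-link whenever $K$ has tunnel number one (Lemma \ref{lemma:double}), for instance whenever $K$ is a $2$-bridge knot. To our knowledge, no nontrivial knot that lies in such a link was previously known to have Property 2R, or even Stable Property 2R. We do not decide whether all fibered knots have Weak Property 2R, nor whether the square knot has Property 2R. Unlike \cite{MZ}, we give no bound on the number of Hopf pairs used.

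The proof runs as follows. The link determines a handlebody over which the closed monodromy of $K_1\#K_2$ extends (Section \ref{sect:ext}). Because the link has two components, the group of the mapping torus has two generators, and this prevents the fibers of $K_1$ and $K_2$ from both compressing in the handlebody (Section \ref{sect:rank}). When neither compresses, the handlebody can be analyzed (Section \ref{sect:structure}) and the homotopy sphere is standard (Section \ref{sect:standard}). The hypothesis on Alexander modules excludes the remaining case (Section \ref{sect:links}).

\section{The $4$-manifold viewpoint: extending the monodromy}\label{sect:ext}

Let $Q\subset S^3$ be a nontrivial fibered knot of genus $g$. Let $Y$ be the result of $0$-framed surgery on $Q$, let $X$ be $D^4$ with the corresponding $2$-handle attached, and let $Q^*\subset Y$ be the dual knot. Then $Y$ fibers over the circle with closed fiber $F$ and monodromy $h$. An isotopy in $Y$ is realized in $S^3$ by isotopies and slides over $Q$. The rational Alexander module $A(Q)$ is $H_1(F;\rat)$, with $t$ acting as $h$. Its order is the Alexander polynomial $\Delta_Q$, of degree $2g$.

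An {\em extension} for $Q$ is a handlebody $H$ with $\bdd H=F$ over which $h$ extends to a diffeomorphism $\Phi$. An essential simple closed curve in $F$ that bounds a disk in $H$ is a {\em meridian of $H$}. A subsurface of $F$ is {\em compressible} if it contains one. The mapping torus $E$ of $\Phi$ has boundary $Y$, and
$$\Sigma(Q,H)=X\cup_Y E$$
is the homotopy sphere of Casson and Gordon \cite{CG1}. We write $B$ for the complement of the $0$-handle in it, so $B$ is $E$ with a $2$-handle attached along $Q^*$.

Let $L^+\subset F$ be a cut system for $H$, that is, a set of $g$ disjoint meridians with connected complement, framed by $F$. Then $E$ is obtained from $Y\times I$ by attaching $2$-handles along $L^+$, followed by $3$-handles and a $4$-handle \cite[Section 2]{MZ}. Hence $\Sigma(Q,H)=\Sigma_{Q\cup L^+}$.

The next result is \cite[Theorem 1.5]{MZ}, except that we also need to know that $V$ is a meridian. We therefore include a version of their argument.

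\begin{prop}\label{prop:ext}
Suppose $L=Q\cup V$ is a two-component R-link. After slides over $Q$, the knot $V$ lies in $F$, is framed by $F$, and is a meridian of an extension $H$. Moreover the union of $L$ with a distant unlink can be slid to $Q\cup L^+$, where $L^+$ is a cut system for $H$. In particular $\Sigma_L\cong\Sigma(Q,H)$.
\end{prop}

\begin{proof}
That $V$ can be slid into $F$, with the framing given by $F$, is a theorem of Scharlemann and Thompson \cite[Section 4]{ST}. Attach to $Y\times I$ a $2$-handle along $V$, two $3$-handles and a $4$-handle. The result is the exterior of a slice disk for $Q$ in a homotopy ball. The kernel of the map from $A(Q)$ to the Alexander module of this exterior is generated by $V$, and by duality it has dimension $g$. So $V,h(V),\dots,h^{g-1}(V)$ are independent in $H_1(F;\rat)$.

An {\em $m$-system} is a set of $m$ disjoint curves in $F$ with connected complement. It determines a compression body $C$ with outer boundary $F$, and any two $m$-systems for $C$ differ by slides in $F$. Surgery on the system gives the manifold $Y(C)$ obtained from $C\cup_F h(C)$ by identifying its two boundary components. Let $C_0=F\times I$ and let $C_1$ be determined by $V$. We construct $C_m$, for $1\le m\le g$, so that
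\begin{enumerate}
\item $C_m$ is determined by an $m$-system spanning the same subspace of $H_1(F;\rat)$ as $V,\dots,h^{m-1}(V)$;
\item $C_m$ contains both $C_{m-1}$ and $h(C_{m-1})$;
\item the union of $Q$ and this system is obtained by handle-slides from $L$ and a distant $(m-1)$-component unlink.
\end{enumerate}
Suppose $C_m$ is given. By (3), $Y(C_m)\cong\#_{m+1}(S^1\times S^2)$. By (2), $C_m$ and $h(C_m)$ are obtained from $h(C_{m-1})$ by attaching $2$-handles along nonseparating curves $c_+$ and $c_-$, respectively, in its inner boundary $S$. So $C_m\cup_F h(C_m)$ is the connected sum of $\#_{m-1}(S^1\times S^2)$ and the manifold $W=W_+\cup_S W_-$ with Heegaard diagram $(S;c_+,c_-)$.

\medskip
{\bf Claim:} If $m<g$ then $c_+$ and $c_-$ can be isotoped apart.
\medskip

\noindent{\em Proof of Claim.} The inner boundary of $C_m$ has positive genus and $\pi_1Y(C_m)$ is free, so $\bdd W$ is compressible. By \cite[Lemma 1.1]{CG2} there is a compressing disk for $\bdd W$ that meets $S$ in a single curve $d$ and misses complete disk systems for $W_\pm$. Say $d$ bounds a disk in $W_-$. Then $d$ is disjoint from $c_+$ and is essential in $S$ compressed along $c_+$. Either $d$ is parallel to $c_-$, or it bounds a punctured torus containing $c_-$. That punctured torus cannot contain $c_+$, since it would then compress to a disk. This proves the claim.

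\medskip
For $m<g$, the curves $c_\pm$ and a system for $h(C_{m-1})$ are now disjoint and homologically independent. Let them determine $C_{m+1}$. Then (1) and (2) hold. The curve $c_-$ bounds a disk in $h(C_m)\subset Y(C_m)$, with the framing given by $F$. So it can be slid over the other components to a distant $0$-framed unknot, which gives (3).

For $m=g$ the surface $S$ is a torus, and $Y(C_g)$ is the connected sum of $\#_g(S^1\times S^2)$ and the closed manifold with genus one diagram $(S;c_+,c_-)$. Therefore $c_+$ and $c_-$ are isotopic and $h(C_g)=C_g$. Cap off $C_g$ with a ball to get $H$.
\end{proof}

\begin{cor}\label{cor:two}
For this extension, the group $\pi_1E$ and the module $A(Q)$ are each generated by two elements.
\end{cor}

\begin{proof}
Since $V$ is a meridian, $\pi_1E$ is a quotient of $\pi_1Y/\langle\langle V\rangle\rangle$. That group is in turn a quotient of $\pi_1(\#_2(S^1\times S^2))$. After Nielsen moves, one of the two generators of $\pi_1E$ lies in $\pi_1H$ and the other maps to $1\in\zed=\pi_1E/\pi_1H$. Hence $H_1(H;\rat)$ is a cyclic module. The kernel of $A(Q)\to H_1(H;\rat)$ is generated by $V$.
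\end{proof}

\section{Why only one summand can compress}\label{sect:rank}

Now suppose $Q=K_1\#K_2$, where the $K_i$ are nontrivial fibered knots with exteriors $M_i$. Then $Y=M_1\cup_TM_2$. The torus $T$ meets $F$ in a curve $\gamma$, and the complement of a collar of $\gamma$ consists of fibers $F_1$ and $F_2$ for the two knots. On $F_i$ the map $h$ is the monodromy $h_i$ of $K_i$. The knot $Q^*$ is the common knot meridian on $T$, framed by $T$.

Given an extension $H$, compress $F_i$ into $H$ as far as possible and fill in spheres with balls. This gives a compression body $C_i\subset H$ between $F_i$ and an incompressible surface $F_i'$, which is connected and has one boundary circle. The compression body is unique up to isotopy (\cite[Section 2]{Bo}, \cite[Chapter 3]{CM}). We may take $C_1$ and $C_2$ to be disjoint and $\Phi$-invariant. The closure $H'$ of their complement is a handlebody, and $H$ is obtained from it by attaching $1$-handles to $F_1'$ and $F_2'$. Some are attached to $F_i'$ exactly when $F_i$ is compressible.

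We need an analogue of Norwood's theorem \cite{No} that composite knots do not have two-generator groups.

\begin{lemma}\label{lemma:rank}
For $i=1,2$ let $\varphi_i$ be an automorphism of a nontrivial finitely generated free group $\Pi_i$, such that $\varphi_i-1$ is invertible on $H_1(\Pi_i;\zed)$. Then $G=(\Pi_1*\Pi_2)\rtimes_{\varphi_1*\varphi_2}\zed$ cannot be generated by two elements.
\end{lemma}

\begin{proof}
First we show that $\varphi_i$ has infinite order. Otherwise it is induced by an automorphism of a finite graph fixing a base vertex \cite{Cu}, and after subdividing no power inverts an edge. Computing from the cellular chain complex gives
$$\det(1-s\varphi_i\mid H_1)=\prod_e(1-s^{|e|})\Big/\prod_w(1-s^{|w|}),$$
where $e$ runs over the orbits of edges and $w$ over the orbits of vertices other than the base vertex. This is nonzero at $s=1$, so the quotient graph is a tree. Pair each $w$ with the edge $e(w)$ of the tree leading from $w$ towards the base. The value at $s=1$ is then the product of the positive integers $|e(w)|/|w|$. So each of them is $1$, the original graph is a tree, and $\Pi_i$ is trivial, a contradiction.

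Let $t$ generate $\zed$ and write $G=G_1*_{\langle t\rangle}G_2$ with $G_i=\Pi_i\rtimes\langle t\rangle$. Consider the Bass--Serre tree. For $x\neq1$ let $\mathcal T_x$ be the set of points fixed by some positive power of $x$. It is empty or a subtree, and $x$ preserves it. Let $Z$ be the commensurator of $\langle t\rangle$, that is, the group of elements commuting with a positive power of $t$. It acts transitively on the edges of $\mathcal T_t$, so it is generated by the groups $Z_i=Z\cap G_i$. Since $\varphi_i$ has infinite order, $Z_i\ne G_i$. Hence $\langle G_1,Z\rangle=G_1*_{\langle t\rangle}Z_2$ is a proper subgroup of $G$, and so is $\langle G_2,Z\rangle$.

Suppose $G$ has two generators. It is torsion-free, is not cyclic, and has abelianization $\zed$, so by Grushko's theorem it is freely indecomposable. Kapovich and Weidmann \cite{KW} show that when such a group acts on a tree, it has generators $x,y$ for which $\mathcal T_x$ meets $\mathcal T_y$ or $y\mathcal T_x$. After conjugating, the two subtrees share the vertex $v$ stabilized by $G_1$, say. Put $U=\langle G_1,Z\rangle$.

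If $v\in\mathcal T_z$, then either $\mathcal T_z=\{v\}$ and $z\in G_1$, or $\mathcal T_z$ contains an edge at $v$. In the latter case $\mathcal T_z=a\mathcal T_t$ and $z\in aZa^{-1}$ for some $a\in G_1$. Either way $z\in U$, and $U$ acts transitively on the vertices of $\mathcal T_z$ in the $G$-orbit of $v$. Thus $x\in U$. If $v\in\mathcal T_y$ then $y\in U$. If instead $y^{-1}v\in\mathcal T_x$, then $y^{-1}v\in Uv$ and again $y\in U$. This contradicts $U\neq G$.
\end{proof}

\begin{cor}\label{cor:oneside}
If $\pi_1E$ is generated by two elements, then at most one of $F_1,F_2$ is compressible.
\end{cor}

\begin{proof}
Collapse $H'$ to a point. The quotient has fundamental group $\Pi_1*\Pi_2$, where $\Pi_i=\pi_1(C_i/F_i')$ is free, and $\Phi$ induces an automorphism preserving each factor. So $\pi_1E$ maps onto $(\Pi_1*\Pi_2)\rtimes\zed$. The map $h-1$ is onto on $H_1(F;\zed)$, so $\Phi-1$ is onto on the quotient $H_1(\Pi_i;\zed)$ and is therefore invertible there. By Lemma \ref{lemma:rank}, one of the $\Pi_i$ is trivial.
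\end{proof}

\section{Extensions in which neither summand compresses}\label{sect:structure}

The use of characteristic submanifolds in this section follows Bonahon \cite{Bo}. Miyazaki \cite{Mi} and Agol and Ren \cite{AR} have used closely related analyses to decide which satellite fibered knots are homotopy-ribbon. We need to keep track of the handlebody itself, so we give direct proofs.

By the {\em pieces} of a surface homeomorphism we mean the periodic and pseudo-Anosov pieces of its canonical Nielsen--Thurston decomposition. They sweep out the Seifert and hyperbolic pieces of the torus decomposition of its mapping torus. In the first two lemmas, $\Phi$ is any orientation-preserving diffeomorphism of a handlebody $H$, and $h$ is its restriction to $F=\bdd H$.

\begin{lemma}\label{lemma:fold}
Let $\Gamma\subset F$ be an $h$-invariant family of disjoint, nonparallel, essential separating curves. Suppose that $\Gamma$ is nonempty and that every meridian meets it. Then some $\gamma\in\Gamma$ satisfies one of the following.
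\begin{enumerate}
\item It is a nonperipheral curve in a compressible periodic piece of $h$.
\item The pieces on its two sides are pseudo-Anosov. They are the ends of a product $S\times I\subset H$, one of whose vertical annuli is a collar of $\gamma$ in $F$. Up to isotopy, this product is invariant under each power of $\Phi$ that preserves $\gamma$ and its sides.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_\Gamma$ be the complement in $F$ of a collar of $\Gamma$. It is incompressible. The characteristic submanifold theory (\cite{JS}, \cite{Jo}) gives a family $\mathcal A$ of disjoint incompressible annuli in $H$, with boundary in $F_\Gamma$ and none parallel into $F$, which is unique up to isotopy and has the following property. If $Z$ is a component of $H$ cut along $\mathcal A$, then one of three things holds:
\begin{itemize}
\item $Z$ is a solid torus meeting $F_\Gamma$ in essential annuli;
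\item $Z$ is an $I$-bundle over a surface of negative Euler characteristic, with horizontal boundary $Z\cap F_\Gamma$;
\item the pair $(Z,Z\cap F_\Gamma)$ is acylindrical, and so has finite mapping class group \cite[Proposition 27.1]{Jo}.
\end{itemize}
Isotope $\Phi$ to preserve $\mathcal A$ and $F_\Gamma$.

There is a meridian disjoint from $\bdd\mathcal A$. Indeed, a nonempty family of incompressible annuli in a handlebody is $\bdd$-compressible, and $\bdd$-compressing an annulus that is not parallel into $F$ produces an essential disk. This meridian cannot be isotoped off $\Gamma$, so it crosses some $\gamma\in\Gamma$ essentially. Let $S_0$ be the component of $F$ cut along $\bdd\mathcal A$ that contains it. Then $\gamma$ is a nonperipheral curve in $S_0$. So $S_0$ is not an annulus, and the component $Z$ containing $S_0$ is not a solid torus.

If $Z$ is acylindrical, a power of $h$ is isotopic to the identity on $S_0$, and (1) holds. Otherwise $Z$ is an $I$-bundle, and the collar of $\gamma$ is one of its vertical annuli. The bundle is a product because $\gamma$ separates $F$. A power of $\Phi$ preserving $\gamma$ and its sides is isotopic on $Z$ to a map $\psi\times\mathrm{id}$. Let $S$ be the piece of $\psi$ adjacent to $\gamma$. If it is pseudo-Anosov then (2) holds. If it is periodic, a power of $h$ is isotopic to the identity on the union of $S\times\bdd I$ and the collar of $\gamma$. This union contains the meridian $\bdd(a\times I)$, for any essential arc $a\subset S$ with both ends on $\gamma$. So (1) holds.
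\end{proof}

The next lemma is a familiar form of the equivariant loop theorem.

\begin{lemma}\label{lemma:equiv}
Let $S\subset F$ be a compressible essential subsurface with $\chi(S)<0$, on which $h$ is isotopic to a periodic map $\rho$. Then there is a simple closed curve in the orbifold $S/\rho$, missing the cone points, all of whose lifts are meridians.
\end{lemma}

\begin{proof}
Give $S$ a $\rho$-invariant hyperbolic metric with geodesic boundary, and let $c\subset S$ be a shortest meridian. Suppose $\rho^i(c)$ crosses $c$. Choose disks bounded by the two curves that meet only in arcs. Among all outermost subdisks of either disk, take one whose arc in $S$ is shortest, and use it to surger the other disk. The new boundary consists of two geodesic arcs, so it is essential. It has corners and is no longer than $c$, so it is isotopic to a shorter meridian. This is a contradiction. Hence the translates of $c$ are disjoint or equal. Take the image of a curve parallel to $c$.
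\end{proof}

We recall the torus decomposition of the exterior $M$ of a nontrivial fibered knot $K$; see \cite{Bu} and \cite{EN}. Write $\mu,\lambda$ for the meridian and longitude of whichever knot is being discussed. The piece $N$ containing $\bdd M$ is the {\em root}, and it meets the fiber in a connected {\em root surface}. The rest of $M$ consists of the exteriors of nontrivial fibered knots $J_j$, the {\em companions}. The rest of the fiber consists of {\em companion fibers}: there are $w_j\ge1$ copies of the fiber of $J_j$, permuted cyclically by the monodromy. Filling $N$ along the meridian of $K$ gives a connected sum of solid tori, one for each $J_j$, in which the knot meridians of the $J_j$ bound disks. (It gives $S^3$ if there are no companions.) There are three kinds of root.
\begin{itemize}
\item $N$ is hyperbolic.
\item $K$ is composite and its companions are its prime summands. Then $N$ is a planar surface times $S^1$, with Seifert fiber $\mu$.
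\item $K$ is a $(p,q)$-cable with $p\ge2$. We include torus knots, which have no companion. The Seifert fiber of $N$ has slope $pq\mu+\lambda$ on $\bdd M$, and slope $q\mu+p\lambda$ on the boundary of the companion exterior. The monodromy has period $|pq|$ on the root surface. The quotient is a disk with two {\em special points}. One is a cone point $u$ of order $p$. The other, $v$, is an inner boundary circle if there is a companion, and a cone point of order $|q|$ otherwise.
\end{itemize}

For the induction we must allow the exteriors of two nontrivial fibered knots to be glued by $\lambda_1=-\lambda_2$, $\mu_1=\mu_2+k\lambda_2$. Call the result their {\em $k$-twisted sum}. It fibers with fiber $F=F_1\cup_\gamma F_2$, and for $k=0$ it is $0$-surgery on $K_1\#K_2$. Let $N_i$ be the root and $S_i\subset F_i$ the root surface of $K_i$.

Say that an extension $H$ of the monodromy is {\em folded} if it contains a $\Phi$-invariant product $S_1\times I$, with ends $S_1$ and $S_2$, having the collar of $\gamma$ as one vertical annulus. The other vertical annuli cut off handlebodies. Each of these is bounded by a companion fiber of $K_1$, an annulus, and a companion fiber of $K_2$. So the companions are matched in pairs $J_j,J_j'$, and
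\begin{equation}\label{eq:fold}
E=(N_1\times I)\cup\bigcup_jE_j .
\end{equation}
Here $E_j$ is the mapping torus of the first return map on one such handlebody $H_j$, and $\bdd E_j$ is a twisted sum of $J_j$ and $J_j'$. The genus of $H_j$ is less than that of $H$.

\begin{prop}\label{prop:structure}
Suppose the monodromy of the $k$-twisted sum of $K_1$ and $K_2$ extends over a handlebody $H$ in which $F_1$ and $F_2$ are incompressible. Then $k=0$, and one of the following holds.
\begin{enumerate}
\item[(a)] Both knots are composite.
\item[(b)] Both roots are hyperbolic, and $H$ is folded.
\item[(c)] The knots are $(p,q)$- and $(p,-q)$-cables, and both or neither have a companion. The map $h$ is isotopic to a periodic map $\rho$ on $S_1\cup_\gamma S_2$. The quotient $P$ contains a simple closed curve $\overline c$, separating $u_1,u_2$ from $v_1,v_2$, whose lifts are meridians and project to it homeomorphically.
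\end{enumerate}
\end{prop}

\begin{proof}
Induct on the genus of $F$, and apply Lemma \ref{lemma:fold} with $\Gamma=\{\gamma\}$.

In case (2) of that lemma, the roots are hyperbolic and $H$ is folded. By induction each $\bdd E_j$ in (\ref{eq:fold}) has twist zero. So the product gives a homeomorphism $N_1\to N_2$ that agrees with the gluing map on $T$ and matches the knot meridians of the companions. Hence $M_1$ is homeomorphic to $N_2$ with the exteriors of the $J_j$ glued in, knot meridian to knot meridian. Filling this manifold along $\mu_2$ gives a connected sum of $3$-spheres. So $M_1$ has an $S^3$ filling along $\mu_1+k\lambda_1$, and $k=0$ by the theorem of Gordon and Luecke \cite{GL} that no nontrivial surgery on a nontrivial knot yields $S^3$. This is (b).

In case (1), both roots are Seifert fibered and their fibers agree on $T$. A composite knot has fiber slope $\mu$, while a cable has slope $n\mu+\lambda$ with $|n|\ge2$. So if one knot is composite then both are, and $k=0$. This is (a).

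It remains to consider cables. Let $K_i$ be a $(p_i,q_i)$-cable and put $n_i=p_iq_i$. Agreement of the fibers means
$$n_1\mu_2+(kn_1-1)\lambda_2=\pm(n_2\mu_2+\lambda_2).$$
So either $n_1=-n_2$ and $k=0$, or $n_1=n_2=\pm2$. The periodic piece $S_1\cup_\gamma S_2$ is compressible, and its quotient $P$ is a sphere with four special points. Let $\overline c\subset P$ be given by Lemma \ref{lemma:equiv}. Its lifts are essential, and they are not peripheral because the $F_i$ are incompressible. So $\overline c$ has two special points on each side.

\medskip
{\bf Claim:} The lifts of $\overline c$ project to it homeomorphically. Each side of $\overline c$ contains either two cone points of the same order, or two boundary circles. In the second case $p_1=p_2$ and $q_1=-q_2$.
\medskip

\noindent{\em Proof of Claim.} Cut $H$ along disjoint disks bounded by the lifts, and isotope $\Phi$ to permute the resulting handlebodies. Let $Z$ be one that lies over the given side of $\overline c$. Its boundary is the union of some companion fibers, which are incompressible in $Z$, and a connected surface $S^*$ on which the first return map is periodic. The quotient $P^*$ of $S^*$ is the given side of $\overline c$, capped off by a disk. This disk contains a cone point exactly when the lifts of $\overline c$ cover it with degree greater than one. So $P^*$ is a sphere with at most three special points.

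Suppose $\chi(S^*)<0$. Every simple closed curve in $P^*$ lifts to inessential or peripheral curves, so $S^*$ is incompressible in $Z$ by Lemma \ref{lemma:equiv}. In particular $S^*\neq\bdd Z$. Apply Lemma \ref{lemma:fold} to $Z$ with $\Gamma=\bdd S^*$. Since $S^*$ is periodic, case (1) holds. So the Seifert fibration of some $N_i$ extends over the root of its companion. But the fiber slope $q_i\mu+p_i\lambda$, with $p_i\ge2$, is neither $\mu$ nor of the form $n\mu+\lambda$. This is a contradiction.

If $S^*$ is a torus, then $P^*$ has three cone points and the return map is a rotation of order $3$, $4$ or $6$. Such a map preserves no slope, so it cannot extend over the solid torus $Z$. If $S^*$ is a disk, its boundary is a meridian of $H$ lying in $F_1$ or $F_2$, which is also impossible. If $S^*$ is a sphere, then $P^*$ has exactly two cone points, of equal order. These must be the two original special points, and the claim holds.

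Finally, suppose $S^*$ is an annulus, joining companion fibers of $K_i$ and $K_j$, where possibly $i=j$. Take the first power of $\Phi$ that preserves these two fibers. Its mapping torus on $\bdd Z$ is a twisted sum of the two companions, and the gluing identifies the Seifert slopes $q_i\mu+p_i\lambda$ and $q_j\mu+p_j\lambda$. By induction the twist is zero, so $q_i/p_i=-q_j/p_j$. Hence $i\ne j$, $p_1=p_2$ and $q_1=-q_2$. Then $P^*$ has two boundary circles and is covered by an annulus, so it has no cone point. This proves the claim.

\medskip
If either knot has a companion, the Claim puts $v_1$ and $v_2$ on the same side of $\overline c$ and gives $n_1=-n_2$, so $k=0$. If both are torus knots then $|n_i|\ge6$, so again $n_1=-n_2$ and $k=0$. In this case $u_1$ and $v_1$ have different orders, so they lie on opposite sides of $\overline c$. After interchanging $p_2$ and $|q_2|$ if necessary, we have (c).
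\end{proof}

Suppose now that $Q$ has $m$ prime summands. Then $F$ is the union of their fibers, which we call the {\em prime fibers}, and a planar surface $R$ with $m$ boundary circles on which $h$ is the identity.

\begin{lemma}\label{lemma:planar}
If $m\ge3$ and the prime fibers are incompressible in an extension $H$, then $R$ contains a nonperipheral meridian.
\end{lemma}

\begin{proof}
Peripheral curves in $R$ are not meridians. If $R$ contains no meridian, Lemma \ref{lemma:fold} applies with $\Gamma=\bdd R$. Case (2) is impossible because $h$ is the identity on $R$. Case (1) would give a prime knot whose root has Seifert fiber $\mu$.
\end{proof}

\section{How a slice disk can help simplify}\label{sect:standard}

We now show that these extensions give the standard sphere. Two of the configurations above reduce directly to smaller genus.

\begin{lemma}\label{lemma:reduce}
\begin{enumerate}
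\item Suppose $H$ is a folded extension for $K_1\#K_2$ in which the companion fibers are incompressible. Then $\Sigma(Q,H)$ is the connected sum of the spheres $\Sigma(J_j\#J_j',H_j)$. It is $S^4$ if there are no companions.
\item Suppose $c\subset R$ is a nonperipheral meridian of an extension $H$. Then $c$ divides $Q$ into summands $Q',Q''$ and divides $H$ into extensions $H',H''$ for them, and $\Sigma(Q,H)\cong\Sigma(Q',H')\#\Sigma(Q'',H'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $\bdd E_j$ has twist zero by Proposition \ref{prop:structure}. In the decomposition (\ref{eq:fold}), the $2$-handle of $B$ is attached to $N_1\times I$ along $\mu_1\times\{\frac12\}$, with the framing given by $T$. This turns $N_1\times I$ into $\widehat N\times I$, where $\widehat N$ is $N_1$ with a $3$-dimensional $2$-handle attached along $\mu_1$. Thus $\widehat N$ is a punctured connected sum of solid tori. It can be built from collars of the companion tori by attaching a $2$-handle along the knot meridian of each $J_j$ and then joining the resulting spheres by $1$-handles. Cross this description with $I$. It exhibits $B$ as the boundary sum of the manifolds obtained from the $E_j$ by attaching $2$-handles along their dual knots.

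(2) Isotope $\Phi$ to be the identity on a disk $D$ bounded by $c$. Then $D$ cuts $H$ into the two extensions. The manifold $E$ is obtained by identifying the copies of $D\times S^1$ in $\bdd E'$ and $\bdd E''$, which are framed neighborhoods of the dual knots. Now $B'\natural B''$ consists of $E'$, $E''$, a $1$-handle joining them, and two $2$-handles. Slide one $2$-handle over the other, along a band that runs over the $1$-handle. The slid handle and the $1$-handle together form a copy of $D\times S^1\times I$ joining $E'$ to $E''$. The other $2$-handle is attached along $Q^*$. So $B\cong B'\natural B''$.
\end{proof}

In case (c) of Proposition \ref{prop:structure} the handlebody need not be folded, and we must first twist $Y$ along tori. Twisting is also the mechanism in \cite[Section 5]{GS}, where it is undone using a $\pm1$-framed unknot, and in \cite[Sections 6 and 7]{MZ}, where the same two twists as below are used for torus knots. The following criterion lets us use a slice disk supplied by induction.

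\begin{lemma}\label{lemma:twist}
Let $T_0\subset Y$ be a separating torus and let $c\subset T_0$ be an essential curve disjoint from $Q^*$. Suppose that $c$, viewed in $S^3$, is smoothly slice and that $T_0$ gives it the $0$-framing. Suppose also that filling one side of $T_0$ along $c$ gives $S^1\times S^2$. Then the Dehn twist of $Y$ along $T_0$, in the direction of $c$, extends to a diffeomorphism of $X$.
\end{lemma}

\begin{proof}
Remove from $X$ a neighborhood of a slice disk for $c$ in the $0$-handle, and call the result $X'$. Its boundary is obtained from $Y$ by surgery on $c$ with the framing given by $T_0$. So $\bdd X'$ is the connected sum of the two sides of $T_0$, each filled along $c$.

Push the support of the twist off $c$, into the side whose filling is $S^1\times S^2$. The twist then induces a diffeomorphism $f$ of $\bdd X'$ that is the identity on the surgery solid torus. Between the support of $f$ and the summing sphere lies a punctured solid torus with meridian $c$, and we may take the puncture to be centered on its core. Rotating this solid torus about its core isotopes $f$ to a full twist along the summing sphere. A circle action on $S^1\times S^2$ with a fixed point at the puncture then isotopes that twist to the identity.

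Hence $f$ extends over $X'$. Extend it by the identity over the neighborhood of the slice disk.
\end{proof}

\begin{thm}\label{thm:standard}
Let $H$ be an extension for a fibered knot $Q$ in which every prime fiber is incompressible. Then $\Sigma(Q,H)$ is diffeomorphic to $S^4$.
\end{thm}

\begin{proof}
Induct on genus. The knot $Q$ is not prime, since $H$ has a meridian. If $Q$ has three or more prime summands, use Lemmas \ref{lemma:planar} and \ref{lemma:reduce}(2); the prime fibers remain incompressible in $H'$ and $H''$. So suppose $Q=K_1\#K_2$ with both $K_i$ prime. In case (b) of Proposition \ref{prop:structure}, use Lemma \ref{lemma:reduce}(1). This leaves case (c).

Let $\overline\gamma\subset P$ be the image of $\gamma$. Choose a curve $\overline c_0$ that meets $\overline\gamma$ twice and separates $u_1,u_2$ from $v_1,v_2$. It encloses the same special points as $\overline c$, so its lifts also project homeomorphically. Define two diffeomorphisms of $F$ that commute with $h$ up to isotopy:
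\begin{itemize}
\item $f_0$ is the product of the Dehn twists along the lifts of $\overline c_0$;
\item $f_\infty$ is the identity on $F_1$ and is $h_2$ on $F_2$.
\end{itemize}
The map $f_0$ covers a single Dehn twist of $P$ along $\overline c_0$. Since $\mu$ meets the Seifert fiber once, $h_2$ differs from $\rho$ on $S_2$ by a $\pm1/pq$ twist in a collar of $\gamma$. So $f_\infty$ covers a single Dehn twist along $\overline\gamma$.

Give $\overline c_0$ slope $0/1$ and $\overline\gamma$ slope $1/0$. The two twists act on slopes by the elementary matrices with off-diagonal entry $\pm2$, and the slope of $\overline c$ has even numerator. By the Euclidean algorithm, some word $f$ in $f_0$ and $f_\infty$ carries the lifts of $\overline c$ to the lifts of $\overline c_0$. Transport $H$ by $f$ to a new extension $H_0$. The lifts of $\overline c_0$ are meridians of $H_0$. The companion fibers are incompressible in $H_0$, because $f$ permutes them.

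\medskip
{\bf Claim:} $H_0$ is folded.
\medskip

\noindent{\em Proof of Claim.} The lifts of $\overline c_0$ bound an invariant family of disks, each meeting $\gamma$ twice. They cut $S_i$ into disks lying over $u_i$, and disks or annuli lying over $v_i$. They cut $H_0$ into components, each of which contains one such region from $S_1$ and one from $S_2$. A component containing two disks is a ball, and so is the product of either disk with $I$. In a component containing two annuli, a collar of their union is the product of either annulus with $I$. Regluing these products along the disks gives $S_1\times I$. This proves the claim.

\medskip
By Lemma \ref{lemma:reduce}(1) and induction, $\Sigma(Q,H_0)\cong S^4$. So the corresponding homotopy ball $B_0$ is standard. Let $c$ be a lift of $\overline c_0$, chosen to miss $Q^*$. It bounds a disk in $H_0\subset B_0$, so it is slice in $S^3=\bdd B_0$, and $F$ gives it the $0$-framing. The vertical torus $T_0$ over $\overline c_0$ is transverse to $F$ along $c$, so it gives the same framing. The side of $T_0$ containing $u_1$ and $u_2$ is fibered by planar surfaces whose boundary curves are parallel to $c$. Filling it along $c$ therefore gives $S^1\times S^2$.

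The diffeomorphism of $Y$ induced by $f_0$ is the twist along $T_0$ in the direction of $c$. By Lemma \ref{lemma:twist} it extends over $X$. The diffeomorphism induced by $f_\infty$ is the identity near $Q^*$. It therefore comes from a diffeomorphism of $S^3$ that is the identity near $Q$, and by Cerf's theorem it also extends over $X$. Hence the diffeomorphism induced by $f$ extends over $X$, and $\Sigma(Q,H)\cong\Sigma(Q,H_0)\cong S^4$.
\end{proof}

{\em Remark:} If the fiber of a knot compresses, the homology classes killed by its compression body form a nonzero invariant isotropic subspace. The Alexander polynomial then has a factor $e(t)e(t^{-1})$ with $e$ not a unit. So Theorem \ref{thm:standard} applies to {\em every} extension for $Q$ when no prime summand has such a factor, for example when $Q$ is any connected sum of torus knots. The case of two torus knots is due to Meier and Zupan \cite{MZ}. For a related result on the doubles of Casson--Gordon balls, see \cite{CK}.

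\section{Connected sums in links that surger to $\#_2(S^1\times S^2)$}\label{sect:links}

It remains to exclude extensions in which exactly one summand compresses. Recall that submodules and quotients of a cyclic $\rat[t^{\pm1}]$-module are cyclic.

\begin{lemma}\label{lemma:alex}
Suppose $K_1\#K_2$ has an extension in which $F_1$ and $F_2$ are incompressible. If $A(K_1)$ and $A(K_2)$ are cyclic, then $\Delta_{K_1}=\Delta_{K_2}$.
\end{lemma}

\begin{proof}
We prove the following by induction on genus.
\begin{quote}
($*$) If the prime fibers of $Q$ are incompressible in an extension, and each prime summand has cyclic module, then the prime summands can be paired off so that partners have the same Alexander polynomial.
\end{quote}
For $Q=K_1\#K_2$ as in the lemma, ($*$) implies the conclusion. Indeed, two partners cannot both be summands of the same $K_i$, since their common polynomial is not a unit and $A(K_i)$ is cyclic.

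If $Q$ has three or more prime summands, ($*$) follows by splitting it along the meridian of Lemma \ref{lemma:planar}. Otherwise $Q$ is the sum of two prime knots. The proof of Theorem \ref{thm:standard} then gives a folded extension, $H$ or $H_0$, with incompressible companion fibers.

The module of each of the two knots is a direct sum. One summand is the homology of its capped-off root surface, and the others are the modules $A(J_j)\otimes_{\rat[t^{\pm w_j}]}\rat[t^{\pm1}]$ carried by its companion fibers. It follows that each companion has cyclic module. By induction the lemma applies to $J_j\#J_j'$ and gives $\Delta_{J_j}=\Delta_{J_j'}$. The product $S_1\times I$ identifies the monodromies of the two root surfaces, and hence also the numbers $w_j$. So the two Alexander polynomials agree.
\end{proof}

\begin{prop}\label{prop:neither}
Suppose $A(K_1)\cong A(K_2)$ and $Q=K_1\#K_2$ lies in a two-component R-link. Then $F_1$ and $F_2$ are incompressible in the extension given by Proposition \ref{prop:ext}.
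\end{prop}

\begin{proof}
By Corollary \ref{cor:two}, $A(K_1)\oplus A(K_2)$ has two generators. The two summands are isomorphic, so they are cyclic. By Corollary \ref{cor:oneside} we may assume that $F_1$ is incompressible.

Suppose $F_2$ is compressible. Then $F_2'$ has smaller genus than $F_2$. It is not a disk, because $\gamma$ is not a meridian. The map induced on $F_2'$ is the monodromy of a fibered knot $K_2'$ in $S^3$. This is \cite[Lemma 1.3]{Mi} together with the Poincar\'e Conjecture; see \cite[Section 2]{AR}. The handlebody $H'$ of Section \ref{sect:rank} is an extension for $K_1\#K_2'$ in which both fibers are incompressible.

The module $A(K_2')$ injects into $H_1(C_2;\rat)$, which is a quotient of $A(K_2)$. So it is cyclic, and Lemma \ref{lemma:alex} gives $\Delta_{K_2'}=\Delta_{K_1}=\Delta_{K_2}$. This contradicts the drop in genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
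The monodromy of $K$ acts symplectically on $A(K)$, so it is rationally conjugate to its inverse. Hence $A(-K)\cong A(K)$, and it suffices to prove the second statement. If one $K_i$ is trivial then so is the other, and \cite{ST} applies. Otherwise let $L$ be a two-component R-link containing $Q=K_1\#K_2$. By Proposition \ref{prop:ext}, $\Sigma_L\cong\Sigma(Q,H)$. By Proposition \ref{prop:neither}, the prime fibers are incompressible in $H$. So $\Sigma_L\cong S^4$ by Theorem \ref{thm:standard}, and $L$ is weakly trivial.
\end{proof}

To dispense with Hopf pairs we use a standard consequence of Waldhausen's theorem. Let $M$ be the exterior of any knot $K$. The double of $M$ is $0$-surgery on $Q=K\#-K$. A properly embedded arc in $M$, with ends missing the knot meridian, doubles to a knot in $S^3-Q$. We frame this knot by the double of a parallel arc.

\begin{lemma}\label{lemma:double}
If disjoint arcs in $M$ have handlebody exterior, then the union of $Q$ and their doubles is slide-trivial.
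\end{lemma}

\begin{proof}
Attach a $3$-dimensional $2$-handle to $M$ along the knot meridian to get a ball. The given arcs and the cocore of the handle form a tangle in this ball, whose double is our link. All framings are zero, by the reflection symmetry. A regular neighborhood of the tangle and the boundary sphere is one side of a Heegaard splitting of the ball. This splitting is standard \cite{Wa}, so the tangle can be changed to a trivial one by isotopies and by sliding ends of arcs over other arcs. Each arc slide doubles to a handle-slide, and a trivial tangle doubles to an unlink.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Let $K$ be hyperbolic and fibered, and let $L=Q\cup V$ be an R-link with $Q=K\#-K$. By Propositions \ref{prop:neither} and \ref{prop:structure}, $H$ is folded. There are no companions, so $H=F_1\times I$, and the product structure presents $Y$ as the double of $M_1$.

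Choose disjoint arcs $a_i\subset F_1$ that cut $F_1$ into a disk. Their exterior in $M_1$ is a handlebody. Their doubles $\bdd(a_i\times I)$ form a cut system for $H$, and any two cut systems differ by slides. By Proposition \ref{prop:ext} and Lemma \ref{lemma:double}, $L$ is stably trivial.

Now let $K$ be the figure-eight knot. By the Claim in the proof of Proposition \ref{prop:ext}, with $m=1$, the curves $V$ and $h(V)$ can be made disjoint. They are homologically independent. Put $V$, $h(V)$ and $\gamma$ in pairwise minimal position. The curve $V$ meets $\gamma$, because $h$ moves every nonperipheral essential curve in the punctured torus $F_i$ to one that crosses it.

In a suitable basis $h_i$ acts on slopes by $\psi^2$, where $\psi=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. Two arcs in $F_i$ can be made disjoint exactly when the determinant of their slopes is $0$ or $\pm1$. So an arc of slope $(a,b)$ misses its image only if $a^2-ab-b^2=\pm1$. The solutions are the slopes $x_n=\psi^n(1,0)$, $n\in\zed$. The determinant of $x_m$ and $x_n$ is, up to sign, the $|m-n|$-th Fibonacci number, so they can be made disjoint only if $|m-n|\le2$. If $V\cap F_i$ contained slopes $x_m$ and $x_n$ with $m<n$, then $h(V)$ would contain $x_{n+2}$ and would cross $V$. Hence $V\cap F_i$ is a single band of parallel arcs, and $h(V)\cap F_i$ is a band of a different slope.

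The ends of the two bands alternate around $\gamma$. So the two ends of the band of $V$ are exactly the maximal runs of points of $V\cap\gamma$ not separated by $h(V)$, and this description is the same from both sides of $\gamma$. The two bands of $V$ therefore fit together to form an annulus. Since $V$ is connected, it meets $\gamma$ just twice.

As $V$ is a meridian of $F_1\times I$, it is isotopic to the double of an arc $a\subset F_1$. Surgery on $V\subset Y$ then gives the double of the exterior of $a$ in $M_1$. This exterior is a retract of $\#_2(S^1\times S^2)$, so its fundamental group is free. It is also irreducible, so it is a handlebody. By Lemma \ref{lemma:double}, $L$ is slide-trivial.
\end{proof}

One might hope to treat all composite knots in this way. The next observation shows that doing so would settle the entire two-component problem.

\begin{prop}\label{prop:universal}
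Every two-component R-link can be changed by one handle-slide into a link that has a composite component. Hence, if all composite knots have Property 2R, or its stable or weak version, then so do all knots.
\end{prop}

\begin{proof}
Choose a ball meeting the link $U\cup V$ in a trivial tangle, with one arc from each component. Let $V'$ be the framed push-off of $V$. Slide $U$ over $V$ using a band whose core lies on the boundary sphere and joins a point of $U$ to a point of $V'$. The new component meets the sphere twice. Its summand inside the ball is the $2$-bridge knot determined by the slope of the core, and we may choose this to be a trefoil. The new component is slice in a homotopy ball and the trefoil is not, so the other summand is nontrivial.
\end{proof}

Two cases that we have not been able to settle seem more approachable.

\medskip
{\em Question One:} Does every fibered knot have Weak Property 2R? For a composite fibered knot, Corollary \ref{cor:oneside} and Theorem \ref{thm:standard} leave only the extensions in which exactly one prime fiber compresses.

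\medskip
{\em Question Two:} If $K$ is hyperbolic and fibered, does $K\#-K$ have Property 2R? By the last paragraph of the proof of Theorem \ref{thm:hyp}, it would suffice to show that $V$ can always be isotoped to meet $\gamma$ twice.

\end{document}
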